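\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lS}{\lambda_{\mathrm{STATS}}}
\newcommand{\lA}{\lambda_{\mathrm{ALG}}}
\newcommand{\lM}{\lambda_{\mathrm{MCMC}}}
\DeclareMathOperator{\smax}{smax}
\DeclareMathOperator{\load}{load}

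\begin{document}

\title[A general theory of MCMC traps]{A general theory of MCMC traps:\\ the geometric rule, lifted chains,\\ and the $n^{2/3}$ threshold for planted clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen, Sheehan and Zadik observed that in tensor PCA and sparse tensor PCA the information-theoretic, low-degree and MCMC thresholds form a geometric progression. They asked whether this is a general law, and why it holds. We prove a black-box lower bound for reversible Markov chains in Gaussian additive models, with an arbitrary prior and an arbitrary finite state space. For a large class of symmetric priors it gives the hardness half of the rule, $\lM\lS\gtrsim\lA^2$, at every temperature. In these models a computational-statistical gap therefore forces a local-to-computational gap. The bound also covers overparametrized and replicated chains. In off-diagonal Rademacher tensor PCA of even order $t$ and dimension $p$, the best threshold of a chain with $B$ bits of state and a Hamiltonian affine in the data is $\tilde\Theta(p^{t/2}/\sqrt B)$, for all $p\le B\le\binom{p}{t/2}$.

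By a different method we prove the conjecture of Gamarnik and Zadik that the planted clique model has the Overlap Gap Property up to clique size $n^{2/3}$, and throughout their predicted range of overparametrizations. This was known only up to size $n^{0.0917}$. With a matching positive result, it locates the MCMC threshold on $k$-vertex subgraphs at $k=\tilde\Theta(n^{2/3})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many high-dimensional estimation problems have a range of signal strengths in which recovery is statistically possible but no efficient estimator is known. Much of the evidence for these computational-statistical gaps comes from lower bounds against restricted classes of estimators. For low-degree polynomials there is a general theory. In a Gaussian additive model, their power can be read off the overlap of two independent draws from the prior \cite{KWB,BEH,TWZ}. There is no such theory for low-temperature Markov Chain Monte Carlo (MCMC). Its lower bounds have been proved one model at a time, by second moment computations that cover only part of the parameter range \cite{GZ,AWZ,CSZ}.

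The few known MCMC thresholds show a pattern. Write $\lS$, $\lA$ and $\lM$ for the signal-to-noise ratios needed by arbitrary estimators, by low-degree polynomials and by local MCMC methods. Chen, Sheehan and Zadik \cite{CSZ} found that, up to logarithmic factors,
\begin{equation}\label{eq:rule}
\lM\cdot\lS\approx\lA^2,
\end{equation}
both in tensor PCA \cite{BGJ} and in sparse tensor PCA. They named \eqref{eq:rule} the \emph{geometric rule}. They pointed out that, were it general, MCMC would be suboptimal in every model with a computational-statistical gap, and they left the following open.
\begin{quote}\centering
Does the geometric rule hold for a large family of models, and what causes it?
\end{quote}

The usual remedy for a suboptimal chain is to \emph{lift} it to a larger state space, by overparametrization, replicas or tempering \cite{GZ,GJX,LSTZ}. A lower bound for one landscape says nothing about the next, so we also ask:
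\begin{quote}\centering
How large must a lift be in order to reach the algorithmic threshold?
\end{quote}

Both questions have a well-known instance outside Gaussian noise. A clique of size $k$ planted in $G(n,1/2)$ can be found efficiently once $k=\Omega(\sqrt n)$ \cite{AKS}. Gamarnik and Zadik \cite{GZ} conjectured that the landscape of dense $k$-vertex subgraphs nevertheless has the Overlap Gap Property (OGP) up to $k\approx n^{2/3}$. For subgraphs on $K\ge k$ vertices they conjectured the OGP when $K\ll\min\{k^2,n^2/k^2\}$, up to logarithmic factors. They proved it for $K\le n^{0.0917}$, and the conjecture is recorded as open in \cite{CSZ}.

\subsection{Contributions}

\subsubsection{A general negative result}
Let $Y=\lambda v+W$, where $v$ has any prior and $W$ is standard Gaussian. Let $\pi_Y$ be the Gibbs measure of any Hamiltonian that is affine in $Y$. Draw a state from the pure-noise measure $\pi_W$, and let $m(x)$ be the conditional mean of $W$ given that the state is $x$. Theorem~\ref{thm:general} says, roughly, that if $\lambda\ip{m(x)}{v}$ has $L^q$ norm at most a small multiple of $q$, then every local reversible chain can be trapped in uninformative states for $e^{\Omega(q)}$ steps. This is a negative counterpart of the black-box positive result of \cite{CSZ}. It requires no estimate of a free energy or of a ground state.

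\subsubsection{The geometric rule}
Theorem~\ref{thm:rule} proves $\lM\lS\gtrsim\lA^2$, at all temperatures, under one geometric condition on the prior. The condition holds for sparse and dense Rademacher tensor PCA, Gaussian block models with any number of equal communities, and all edge-transitive planted subgraphs.

The proof explains the rule. By log-concavity, the signal multiplies the average Gibbs weight of a state $x$ by at most $e^{\lambda\ip{m(x)}{v}}$. A state carries at most about $\lS^2$ bits of information on the noise, so $\|m(x)\|_2\le\lS$ however low the temperature is. Symmetry lets us compare $m(x)$ with a multiple of $x$, and the gain is at most about $e^{\lambda\lS\ip{x}{v}}$. The corresponding weight in the low-degree likelihood ratio is $e^{\lambda^2\ip{x}{v}}$. Equating $\lambda\lS$ with $\lA^2$ gives \eqref{eq:rule}.

\subsubsection{Lifted chains}
In this explanation $\lS^2$ enters only as the number of bits in a state. Theorem~\ref{thm:lift} accordingly bounds all chains with $B$ bits of state, for every prior. For off-diagonal tensor PCA of order $t$ in dimension $p$, such chains need $\lambda^2B=\tilde\Omega(p^t)$, and this is tight for even $t$ (Theorem~\ref{thm:tpca}). So no lift reaches $\lA\approx p^{t/4}$ with fewer than about $p^{t/2}$ bits.

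\subsubsection{Planted clique}
Theorem~\ref{thm:pcneg} proves the OGP, and a bottleneck at every temperature, whenever $K\log(en/K)=o(\min\{k^2,n^2/k^2\})$. Theorem~\ref{thm:pcpos} shows that the boundary $K\approx n^2/k^2$ is correct up to logarithmic factors. For $K=k$, local MCMC fails when $k=o(n^{2/3}/\log^{1/3}n)$ and succeeds when $k\ge Cn^{2/3}\log^{1/3}n$. Bernoulli noise is not log-concave, so this needs another idea. We show that a small bonus on a vertex is worth no more than a noisy twin of that vertex, and that a twin is worth no more than one extra independent vertex.

\subsubsection{Scope}
As in \cite{BGJ,GZ,AWZ,CSZ}, failure of MCMC means failure from a suitable initial distribution, which depends on the instance. We do not prove failure from a start that is independent of the data. We prove one direction of \eqref{eq:rule} in general, and matching positive results only for tensor PCA and planted clique.

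\subsection{Asymptotic Notation}
The symbols $O,o,\Omega,\omega,\Theta$ have their usual meaning, and a tilde hides polylogarithmic factors in the dimension. Positive constants $C,c$ may change from line to line. We write $z_+=\max\{z,0\}$, and $\|Z\|_{L^q}=(\E|Z|^q)^{1/q}$ for a random variable $Z$. An event holds w.h.p.\ if its probability tends to one.

\section{Main Negative Result}\label{sec:general}

Let $\mu$ be a probability measure on the unit sphere of $\R^d$. We observe
\[
Y=\lambda v+W,\qquad v\sim\mu,\quad W\sim N(0,I_d)\ \text{independent}.
\]
Let $\X$ be any finite set, not necessarily related to the support of $\mu$. For arbitrary maps $\Phi:\X\to\R^d$ and $\Phi_0:\X\to\R$, define
\begin{equation}\label{eq:H}
H_Y(x)=\ip{Y}{\Phi(x)}+\Phi_0(x),\qquad \pi_Y(x)\propto e^{H_Y(x)}.
\end{equation}
The inverse temperature is absorbed into $\Phi$, and $\Phi_0$ is a regularizer.

\begin{definition}
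A chain $P_Y$ that is reversible for $\pi_Y$ is \emph{$\Delta$-local} if there is a stochastic matrix $J$, not depending on $Y$, with $P_Y(x,y)\le\Delta J(x,y)$ for all $x\ne y$.
\end{definition}

A Metropolis chain with any data-independent proposal is $1$-local, even if it makes long jumps. Every reversible chain on a fixed graph of maximum degree $\Delta$ is $\Delta$-local.

A \emph{target} is a measurable set $\cS$ of pairs $(x,v)$, read as ``the state $x$ is informative about $v$''. Its \emph{guessing probability} is $g(\cS)=\max_x\mu\{v:(x,v)\in\cS\}$.

\begin{definition}
Let $q\ge2$. The Hamiltonian has a \emph{$q$-trap} if there are distributions $\nu_{v,W}$ on $\X$ such that every $\Delta$-local chain started from $X_0\sim\nu_{v,W}$ satisfies
\begin{equation}\label{eq:trap}
\P\big((X_s,v)\in\cS\text{ for some }s<T\big)\le T\big(2e^q g(\cS)+\Delta e^{-q}\big)
\end{equation}
for all targets $\cS$ and integers $T\ge1$. The probability is over $v$, $W$ and the chain.
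\end{definition}

In particular, a trapped chain needs $\Omega(e^q/\Delta)$ steps to hit any target with guessing probability at most $e^{-2q}$. Our criterion for a trap involves only the pure-noise model. Put
\[
\bar\pi(x)=\E\,\pi_W(x),\qquad m(x)=\frac{\E[W\pi_W(x)]}{\bar\pi(x)},\qquad a(x)=q+\log\Big(1+\frac1{|\X|\bar\pi(x)}\Big).
\]

\begin{assumption}\label{ass:main}
For every $x\in\X$, with $v\sim\mu$,
\[
\lambda\,\big\|\ip{m(x)}{v}_+\big\|_{L^q}\le e^{-5}\sqrt{q\,a(x)}.
\]
\end{assumption}

Since $a(x)\ge q$, it suffices that the left side is at most $e^{-5}q$. The extra term in $a(x)$ allows for states that are rare under the noise.

\begin{theorem}[General negative result]\label{thm:general}
Let $q\ge2$ and let Assumption~\ref{ass:main} hold. Suppose also one of the following.
\begin{enumerate}[(a)]
\item $\lambda\max_x\|\Phi(x)\|_2\le e^q$.
\item $\Phi_0$ is constant, and a group of orthogonal maps $\gamma$ of $\R^d$ preserves $\mu$ and acts transitively on $\X$, with $\Phi(\gamma x)=\gamma\Phi(x)$.
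\end{enumerate}
Then the Hamiltonian \eqref{eq:H} has a $q$-trap.
\end{theorem}

The proof is given in Section~\ref{sec:proofgeneral}.

\section{Application: The Geometric Rule}

\subsection{The model}
Let $\mu$ be uniform on a finite subset $\X$ of the unit sphere with $|\X|\ge2$. We consider the posterior at an arbitrary temperature, that is, $H_Y(x)=\beta\ip{Y}{x}$ on $\X$.

Set $\lS=\sqrt{2\log|\X|}$. The mutual information of $v$ and $Y$ is at most $\lambda^2/2$, so by Fano's inequality exact recovery requires $\lambda\ge(1-o(1))\lS$ as $|\X|\to\infty$. Using the true exact recovery threshold in its place would only weaken our theorem, up to this factor $1-o(1)$.

Let $v,v'\sim\mu$ be independent. The squared norm of the degree-$q$ likelihood ratio is \cite{KWB}
\[
\mathrm{LD}_q(\lambda)=\sum_{j=0}^q\frac{\lambda^{2j}}{j!}\,\E\ip{v}{v'}^j ,
\]
and every term is nonnegative. For even $q$, let $\lA(q)$ be the largest $\lambda$ with $\mathrm{LD}_q(\lambda)\le e^q$. The usual low-degree hardness condition $\mathrm{LD}_q(\lambda)=O(1)$, with $q\to\infty$, implies $\lambda\le\lA(q)$. Put $\kappa_q=\|\ip{v}{v'}\|_{L^q}$. Then $(\lambda^2\kappa_q/q)^q\le\mathrm{LD}_q(\lambda)\le e^{\lambda^2\kappa_q}$, so
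\begin{equation}\label{eq:kappa}
q/\kappa_q\le\lA(q)^2\le e\,q/\kappa_q.
\end{equation}

\begin{assumption}\label{ass:sym}
A finite group of orthogonal maps acts transitively on $\X$. For $x,y\in\X$, let $\bar y^{x}$ be the average of $\gamma y$ over the group elements $\gamma$ that fix $x$. For some $\rho\ge1$ and all $x,y,v\in\X$,
\[
\ip{x-\bar y^{x}}{v}\le\rho\,\big(1-\ip xy\big)\,|\ip xv|.
\]
\end{assumption}

In words, a random step away from $x$ destroys on average a fraction of the overlap with $v$ that is at most proportional to the squared length of the step.

\begin{proposition}\label{prop:examples}
Assumption~\ref{ass:sym} holds in the following cases.
\begin{enumerate}[(1)]
\item With $\rho=1$, if the group is transitive and the stabilizer of $x$ fixes no vector of $\mathrm{span}(\X)$ other than the multiples of $x$. This includes $k$-sparse Rademacher tensor PCA observed on $t$-sets of distinct indices, for any $k\ge t$, $\mathbb Z_2$-synchronization on any edge-transitive hypergraph, and the centered block model with any number of equal communities.
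\item If $\X$ consists of the normalized edge indicators of all copies of a fixed uniform hypergraph in the complete one. Here $\rho$ is the number of edges divided by the size of the smallest edge orbit of the automorphism group. So $\rho=1$ for edge-transitive hypergraphs.
\item With $\rho=1$ for $\{x^{\otimes t}:x\in\X\}$, if $\X$ has nonnegative overlaps and satisfies the assumption with $\rho=1$. This includes the binary sparse tensor PCA of \cite{CSZ}.
\end{enumerate}
\end{proposition}

\subsection{The negative result}

\begin{theorem}[Geometric Rule: Negative Result]\label{thm:rule}
Let Assumption~\ref{ass:sym} hold and let $q\ge2$ be even. If
\[
\lambda\le\frac{e^{-6}}{\rho}\cdot\frac{\lA(q)^2}{\lS},
\]
then for every $\beta\ge0$ the Hamiltonian $\beta\ip Yx$ has a $q$-trap. Started from it, every $\Delta$-local chain satisfies
\[
\P\Big(\max_{s<T}|\ip{X_s}{v}|\ge\frac{e^3q}{\lA(q)^2}\Big)\le(\Delta+2)\,Te^{-q}.
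\]
\end{theorem}

Proposition~\ref{prop:examples} and Theorem~\ref{thm:rule} are proved in Section~\ref{sec:proofgauss}.

\begin{remark}[Zero temperature]
The bound does not depend on $\beta$. Letting $\beta\to\infty$ in the Metropolis chain, with everything else fixed, gives the same bound for the randomized greedy algorithm from its worst initial state.
\end{remark}

\begin{remark}[Reading off thresholds]
By \eqref{eq:kappa}, one moment of the overlap is all that must be computed. Take the $k$-sparse Rademacher model of order $t$ in dimension $p$. The size $z$ of the intersection of two random supports satisfies $\|z\|_{L^s}\le C(s+k^2/p)$. Hypercontractivity \cite[Theorem 9.21]{OD} then gives $\kappa_q\le C_t\,(q(q+k^2/p))^{t/2}k^{-t}$. With $q\approx\log^2p$ we obtain
\[
\lM=\tilde\Omega\big(\min\{k,\sqrt p\}^t/\sqrt k\big).
\]
For the binary prior, $\kappa_q\le C_t(q+k^2/p)^tk^{-t}$, and $q\approx k^2/p+\log^2p$ returns the formula $\min\{k^{t-1/2},p^{t-1}/k^{t-3/2}\}$ of \cite{CSZ}.
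\end{remark}

\section{Application: Lifted Chains}

\subsection{The negative result}
We return to an arbitrary prior and an arbitrary Hamiltonian \eqref{eq:H}. This covers overparametrized factorizations on a grid, coupled replicas, and parallel tempering. Let
\[
\sigma_q=\sup_{\|u\|_2=1}\|\ip uv\|_{L^q}.
\]

\begin{theorem}[Lifted Chains: Negative Result]\label{thm:lift}
Let $B\ge q\ge2$ and $\lambda\sqrt B\le e^{-6}q/\sigma_q$. Then every Hamiltonian \eqref{eq:H} with $|\X|\le e^B$ and $\lambda\max_x\|\Phi(x)\|_2\le e^q$ has a $q$-trap.
\end{theorem}

When $\sigma_q$ is comparable to $\kappa_q$, the condition reads $\lambda\sqrt B\lesssim\lA(q)^2$. This is the geometric rule with $\sqrt B$ in place of $\lS$, and with no symmetry assumption.

\subsection{Tightness for tensor PCA}
Fix $t\ge2$. Let $\theta$ be uniform on $\{\pm1\}^p$ and $\theta_I=\prod_{i\in I}\theta_i$. For each $t$-subset $I$ of $[p]$ we observe $Y_I=\lambda\binom pt^{-1/2}\theta_I+W_I$.

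\begin{theorem}[Tensor PCA: Threshold for Lifted Chains]\label{thm:tpca}
Let $q=\log^2p$, let $B\ge p$ be an integer, and let $p$ be large. Consider all Hamiltonians \eqref{eq:H} with $|\X|\le2^B$ and $\lambda\max_x\|\Phi(x)\|_2\le p^{\log p}$.
\begin{enumerate}[(1)]
\item If $\lambda^2B\le p^t/(\log p)^{2t}$, every one of them has a $q$-trap.
\item If $t$ is even, $B\le\binom p{t/2}$ and $\lambda^2B\ge C_tp^t$, one of them has no $q$-trap. More precisely, w.h.p.\ its Glauber dynamics, from any initial state, hits a target of guessing probability $\exp(-p^{\Omega(1)})$ in polynomial time with probability $\Omega(1)$.
\end{enumerate}
\end{theorem}

The target in (2) is constant correlation with $B$ of the products $\theta_I$, $|I|=t/2$. Both theorems are proved in Section~\ref{sec:proofgauss}. The restriction to distinct indices matters, because partial traces over repeated indices make $\sigma_q$ much larger.

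\section{Application: Planted Clique}

\subsection{The model}
Plant a clique on a $k$-set $\PC$ in $G(n,1/2)$, and fix $k\le K\le n/2$. For a $K$-set $S$, let $H(S)$ be the number of edges minus the number of non-edges inside $S$. Define
\[
\pi_\beta(S)\propto e^{\beta H(S)},\qquad \Gamma(z)=\max\{H(S):|S|=K,\ |S\cap\PC|=z\}.
\]
We call $|S\cap\PC|$ the overlap of $S$. The landscape has the \emph{OGP} \cite{GZ} if for some level $r$ the set $\{z:\Gamma(z)\ge r\}$ has points on both sides of an interval of overlaps and none inside it. Chains move on the Johnson graph, swapping one vertex at a time, and the Metropolis chain proposes a uniformly random swap. Put
\[
L=\log(en/K),\qquad h=\sqrt{K/L},\qquad \ell_0=kK/n.
\]
Here $\ell_0$ is the mean overlap of a uniformly random $K$-set.

\subsection{The positive result}

\begin{theorem}[Planted Clique: Positive Result]\label{thm:pcpos}
Suppose $K\ge C_0n^2\log n/k^2$ for a large constant $C_0$.
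\begin{enumerate}[(1)]
\item W.h.p.\ $\Gamma$ is strictly increasing on $\{\lfloor\ell_0\rfloor,\dots,k\}$.
\item If $K=k$ and $6\log n\le\beta\le\infty$, then w.h.p.\ the Metropolis chain from a uniformly random start hits $\PC$ within $n^5$ steps.
\end{enumerate}
\end{theorem}

\subsection{The negative result}

\begin{theorem}[Planted Clique: Negative Result]\label{thm:pcneg}
Suppose that
\begin{equation}\label{eq:range}
KL=o\big(\min\{k^2,\ n^2/k^2\}\big).
\end{equation}
For every $\delta>0$ there is $c_\delta\in(0,1)$ such that the following holds for all large $n$. Let $\ell=\lfloor c_\delta h\rfloor$, let $\cA$ be the family of $K$-sets with overlap below $\ell$, and let $\cB$ be the family with overlap in $[\ell,2\ell]$.
\begin{enumerate}[(1)]
\item (Bottleneck) For every $\beta\ge0$, with probability at least $1-\delta$,
\[
\pi_\beta(\cB)\le\exp\big(-\ell^2\max\{\beta,1/h\}\big)\,\pi_\beta(\cA).
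\]
\item (OGP) With probability at least $1-\delta$,
\[
\max_{\ell\le z\le2\ell}\Gamma(z)+\ell^2\ \le\ \max_{z<\ell}\Gamma(z)\ <\ \Gamma(k).
\]
\end{enumerate}
\end{theorem}

These two theorems are proved in Sections~\ref{sec:proofpos} and~\ref{sec:proofneg}. Since $\delta$ is arbitrary, the OGP holds w.h.p.\ under \eqref{eq:range}. The location $h$ and the depth $h^2$ of the gap have the orders predicted in \cite{GZ}.

\begin{remark}[Hitting times]
Start any chain on the Johnson graph with stationary measure $\pi_\beta$ from $\pi_\beta(\cdot\mid\cA)$. At each time it is in $\cB$ with probability at most $\pi_\beta(\cB)/\pi_\beta(\cA)$, and it cannot leave $\cA$ without entering $\cB$. So at every temperature it needs $\exp(\Omega(\sqrt{K/L}))$ steps to reach overlap $\ell=o(k)$. This is superpolynomial once $K\ge\log^4n$.
\end{remark}

\begin{remark}[The geometric rule again]
In the Gaussian analogue of this model with $k\ge\sqrt n$, one has $\lambda\approx k$ and $\lA\approx\sqrt n$, and a state has about $K$ bits. The rule $\lambda\sqrt B\approx\lA^2$ becomes $k\sqrt K\approx n$, which is the boundary between the two theorems.
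\end{remark}

\section{Further Comparison with Previous Work}

\subsection{Comparison with \texorpdfstring{\cite{BGJ,BEH,AWZ,CSZ}}{earlier Gaussian lower bounds}}
Ben Arous, Gheissari and Jagannath \cite{BGJ} use the symmetry of the noise to produce a free energy barrier in tensor PCA at a fixed temperature. Bandeira et al.\ \cite{BEH} carry such an argument to general symmetric priors and connect it to low-degree hardness. Their condition is roughly $\beta\lambda\lesssim\lA^2$, which becomes void as $\beta\to\infty$. Theorem~\ref{thm:rule} shows that $\beta$ can be replaced by $\lS$. Low temperatures were previously reached by second moment estimates for the binary sparse prior \cite{AWZ,CSZ}. In \cite{CSZ} these need $k\le p^{\alpha_0}$ with $\alpha_0$ small when $t=2$, and $k=o(p^{(t-2)/(t+2)})$ when $t\ge3$. None of these works treats general lifts.

\subsection{Comparison with \texorpdfstring{\cite{DH,LSTZ,DS}}{memory bounds and improved local methods}}
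Dudeja and Hsu \cite{DH} prove trade-offs for tensor PCA between memory, sample size and the number of passes over the data. Their bounds apply to all streaming algorithms, but weaken with each pass. Theorem~\ref{thm:lift} applies only to reversible chains, but allows superpolynomially many accesses to the whole data. Lovig et al.\ \cite{LSTZ} and Das and Schramm \cite{DS} reach $\lA$ with local methods, using lifts with chosen initializations, or annealing with averaging of the iterates. Our results concern the states visited from a bad initialization and do not rule out such methods.

\subsection{Comparison with \texorpdfstring{\cite{GZ,CMZ,GJX}}{work on planted clique}}
The phase diagram conjectured in \cite{GZ} has an OGP phase, an informative phase in which $\Gamma$ increases, and an uninformative phase $K\gg k^2$. We establish the first, and the second up to logarithmic factors. We do not treat the third. The proof in \cite{GZ} determines the value of the densest $K$-subgraph of $G(n,1/2)$ to within the depth of the gap, which limits it to small $K$. Our proof never determines that value. Chen, Mossel and Zadik \cite{CMZ} prove failure of a different chain, whose states are cliques. Gheissari, Jagannath and Xu \cite{GJX} reach $k\approx\sqrt n$ with a chain on all $2^n$ vertex sets, started from the whole graph.

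\section{Proof of the General Negative Result}\label{sec:proofgeneral}

Define
\[
Q(x,y)=\E[\pi_W(x)\pi_W(y)]/\bar\pi(x).
\]
This is a stochastic matrix, it is reversible for $\bar\pi$, and it does not depend on $v$. We write $Qf(x)=\sum_yQ(x,y)f(y)$.

\begin{lemma}\label{lem:tilt}
For every $x\in\X$ the following hold.
\begin{enumerate}[(1)]
\item $m(x)=\Phi(x)-Q\Phi(x)$ and $\|m(x)\|_2^2\le2\log(1/\bar\pi(x))$.
\item For $f:\X\to\R$, the probability measure $\pi_W^f\propto e^{H_W+f}$ satisfies $\E\,\pi^f_W(x)\le\bar\pi(x)\,e^{f(x)-Qf(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\nabla_W\pi_W(x)=\pi_W(x)\big(\Phi(x)-\sum_y\pi_W(y)\Phi(y)\big)$, so the identity is Gaussian integration by parts. Next, $m(x)$ is the mean of a law whose density with respect to the Gaussian is at most $1/\bar\pi(x)$. By Jensen's inequality,
\[
e^{\|m(x)\|_2^2}\le\E e^{\ip{m(x)}W}/\bar\pi(x)=e^{\|m(x)\|_2^2/2}/\bar\pi(x).
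\]

(2) The function $\log\pi_W^f(x)-\|W\|_2^2/2$ is jointly concave in $(W,f)$, because log-sum-exp is convex. By Pr\'ekopa's theorem \cite{Pre}, marginals of log-concave functions are log-concave. Hence $f\mapsto\log\E\,\pi_W^f(x)$ is concave. At $f=0$ its value is $\log\bar\pi(x)$, and its partial derivative in $f(y)$ is $\mathbf 1\{y=x\}-Q(x,y)$. A concave function lies below its tangent plane.
\end{proof}

Write $s_v(x)=\lambda\ip v{\Phi(x)}$, so that $H_Y=H_W+s_v$, and put
\[
\varphi_v=s_v-Qs_v=\lambda\ip{m(\cdot)}v.
\]
If $\varphi_v\le a$ everywhere, Lemma~\ref{lem:tilt} would show that $\pi_Y$ itself is uninformative. In general we subtract from $s_v$ a penalty that restores this inequality, and show that the chain rarely feels the penalty. The penalty solves an obstacle problem, as in optimal stopping or the divisible sandpile \cite{LP}.

\begin{lemma}\label{lem:penalty}
Under the hypotheses of Theorem~\ref{thm:general} there are functions $U_v:\X\to[0,\infty)$ with
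\begin{equation}\label{eq:obstacle}
U_v=(\varphi_v-a+QU_v)_+
\end{equation}
such that $\E_v\min\{1,U_v(y)\}\le e^{-2q}/2$ for every $y\in\X$.
\end{lemma}

\begin{proof}
Iterate the monotone map $U\mapsto(\varphi_v-a+QU)_+$ from $U=0$. The map sends $\bar U=s_v-\min s_v$ to $(\bar U-a)_+\le\bar U$. So the iterates increase to a solution of \eqref{eq:obstacle} with $0\le U_v\le\bar U$.

\emph{Case (a).} Here $U_v\le\Lambda:=2e^q$. Since $a\ge2$, and $(z-1)_+\le(1-1/\Lambda)z$ for $z\in[0,\Lambda]$,
\[
U_v\le(\varphi_v-a+1)_++(QU_v-1)_+\le(\varphi_v-a/2)_++(1-1/\Lambda)\,QU_v.
\]
Take the expectation over $v$ and then the maximum over states. As $Q$ does not depend on $v$,
\[
\max_y\E_vU_v(y)\le\Lambda\max_y\E_v\big(\varphi_v(y)-a(y)/2\big)_+.
\]
At each state, Assumption~\ref{ass:main} and $a\ge q\ge2$ give
\[
\E_v(\varphi_v-a/2)_+\le(a/2)^{1-q}\,\E_v(\varphi_v)_+^q\le\frac a2\,(2e^{-5})^q\Big(\frac qa\Big)^{q/2}\le\frac q2\,(2e^{-5})^q.
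\]
Hence $\E_vU_v(y)\le q(2e^{-2})^qe^{-2q}\le e^{-2q}/2$.

\emph{Case (b).} Now $\bar\pi$ is uniform and $a$ is constant. We follow Garsia's proof of the maximal ergodic inequality \cite{Gar}. Let $\Omega_v=\{U_v>0\}$. The function $U_v-QU_v$ has mean zero under $\bar\pi$. It equals $\varphi_v-a$ on $\Omega_v$ and is nonpositive elsewhere. With H\"older's inequality, this gives
\[
a\,\bar\pi(\Omega_v)\le\sum_{x\in\Omega_v}\bar\pi(x)\varphi_v(x)\le\Big(\sum_x\bar\pi(x)\varphi_v(x)_+^q\Big)^{1/q}\bar\pi(\Omega_v)^{1-1/q}.
\]
Thus $\bar\pi(\Omega_v)\le a^{-q}\sum_x\bar\pi(x)\varphi_v(x)_+^q$, and $\E_v\bar\pi(\Omega_v)\le e^{-5q}$ by Assumption~\ref{ass:main}. The construction satisfies $U_{\gamma v}(\gamma y)=U_v(y)$. So $\P(y\in\Omega_v)$ does not depend on $y$, and it equals $\E_v\bar\pi(\Omega_v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\nu=\nu_{v,W}\propto\pi_Ye^{-U_v}$. This is $\pi_W^f$ for $f=s_v-U_v$, which does not depend on $W$. By \eqref{eq:obstacle}, $f-Qf=\varphi_v-U_v+QU_v\le a$. So Lemma~\ref{lem:tilt} gives, for every $v$ and $x$,
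\begin{equation}\label{eq:dom}
\E_W\,\nu(x)\le\bar\pi(x)e^{a(x)}=e^q\big(\bar\pi(x)+1/|\X|\big).
\end{equation}
The right side does not depend on $v$ and sums to $2e^q$.

Define a second chain $\tilde X$ that proposes a move $x\to y$ from $P_Y$ and vetoes it with probability $(1-e^{U_v(x)-U_v(y)})_+$. It is reversible for $\nu$. Start it at $\tilde X_0=X_0\sim\nu$, and couple it with $X$ until the first veto. Given $(v,W)$, each $\tilde X_s$ has law $\nu$. By \eqref{eq:dom}, $\P((\tilde X_s,v)\in\cS)\le2e^qg(\cS)$.

A move to $y$ is vetoed with probability at most $\min\{1,U_v(y)\}$. So a veto occurs at a given step with probability at most
\[
\Delta\,\E_v\sum_{x,y}\E_W[\nu(x)]\,J(x,y)\min\{1,U_v(y)\}\le\Delta\cdot2e^q\cdot\frac{e^{-2q}}2=\Delta e^{-q},
\]
by \eqref{eq:dom} and Lemma~\ref{lem:penalty}. A union bound over $s<T$ proves \eqref{eq:trap}.
\end{proof}

\section{Proofs for the Gaussian Applications}\label{sec:proofgauss}

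\subsection{The geometric rule}

\begin{proof}[Proof of Theorem~\ref{thm:rule}]
We are in case (b) of Theorem~\ref{thm:general}, with $\Phi(x)=\beta x$. The measure $Q(x,\cdot)$ is invariant under the stabilizer of $x$. Lemma~\ref{lem:tilt}(1) and Assumption~\ref{ass:sym} therefore give
\[
\ip{m(x)}v=\beta\sum_yQ(x,y)\ip{x-\bar y^x}v\le\rho\,|\ip xv|\ \beta\sum_yQ(x,y)\big(1-\ip xy\big)=\rho\,|\ip xv|\,\ip{m(x)}x.
\]
Since $\bar\pi$ is uniform, $\ip{m(x)}x\le\|m(x)\|_2\le\lS$. By transitivity, $\|\ip xv\|_{L^q}=\kappa_q$ for all $x$. By \eqref{eq:kappa},
\[
\lambda\|\ip{m(x)}v_+\|_{L^q}\le\lambda\rho\,\lS\cdot e\,q/\lA(q)^2\le e^{-5}q.
\]
So Assumption~\ref{ass:main} holds and there is a $q$-trap. Finally, $e^3q/\lA(q)^2\ge e^2\kappa_q$, and the target $\{|\ip xv|\ge e^2\kappa_q\}$ has guessing probability at most $e^{-2q}$ by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
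In all cases $\bar y^x$ is fixed by the stabilizer of $x$, and $\ip{\bar y^x}x=\ip xy$.

(1) The hypothesis forces $\bar y^x=\ip xy\,x$, which gives the assumption. In the Rademacher model, use signed permutations. Sign changes outside the support force a fixed vector to vanish on every $t$-set not contained in the support. On the other $t$-sets the stabilizer is transitive, so the vector is a multiple of $x$. For synchronization, use sign changes and automorphisms. The automorphisms fix the all-ones assignment and are transitive on edges. In the block model the stabilizer has two orbits on pairs, within and between communities, and centering removes one of the two fixed directions.

(2) Off the support of $x$, the vector $x-\bar y^x$ is nonpositive. On the support it is nonnegative and constant on edge orbits, and its inner product with $x$ is $1-\ip xy$. Hence $x-\bar y^x\le\rho(1-\ip xy)\,x$ entrywise. Take the inner product with $v\ge0$.

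(3) For $\rho=1$ and nonnegative overlaps, the assumption reads $\E_\gamma\ip{\gamma y}v\ge\ip xy\ip xv$, with $\gamma$ uniform in the stabilizer of $x$. Jensen's inequality gives $\E_\gamma\ip{\gamma y}v^t\ge\ip xy^t\ip xv^t$. Binary $k$-sparse vectors are the $1$-uniform case of (2).
\end{proof}

\subsection{Lifted chains}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Both $B$ and $a(x)$ are at least $q$, so $\log(1/\bar\pi(x))\le B+a(x)\le2Ba(x)/q$. By Lemma~\ref{lem:tilt}(1),
\[
\lambda\|\ip{m(x)}v\|_{L^q}\le\lambda\sigma_q\|m(x)\|_2\le2\lambda\sigma_q\sqrt{Ba(x)/q}\le e^{-5}\sqrt{q\,a(x)}.
\]
Now apply case (a) of Theorem~\ref{thm:general}.
\end{proof}

For tightness we use the spiked matrix theorem of Liu, Mohanty, Raghavendra, Rajaraman and Wu, with their parameter $\kappa$ set to $1/4$.

\begin{theorem}[\cite{LMRRW}]\label{thm:LMRRW}
There are constants $\lambda_0,c>0$ with the following property. Let $Z$ be a $B\times B$ symmetric matrix with spectrum in $[1/4,3/4]$, and let $u\in\{\pm1\}^B$. Run Glauber dynamics for the measure proportional to $\exp(\frac12x^\top(Z+\lambda_0uu^\top/B)x)$ on $\{\pm1\}^B$, from any state. For some $T=\tilde\Theta(B^5)$, all but an $o(1)$ fraction of the times $s\le T$ satisfy $\E|\ip{X_s}u|\ge cB$.
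\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:tpca}]
Hypercontractivity gives $\sigma_q\le q^{t/2}\binom pt^{-1/2}$. So part (1) follows from Theorem~\ref{thm:lift}.

For part (2), let $r=t/2$. Choose a family $\mathcal F$ of $B$ distinct $r$-subsets of $[p]$ that minimizes the sum of the squared degrees. Its degrees differ by at most one, since otherwise one member could be moved from a higher-degree index to a lower-degree one. So each member meets at most $2r^2B/p$ members. For $I,I'\in\mathcal F$, let $M_{II'}=Y_{I\cup I'}$ if $I\cap I'=\emptyset$, and $M_{II'}=0$ otherwise. Put $u=(\theta_I)_{I\in\mathcal F}$ and $\beta=\lambda_0\binom pt^{1/2}/(\lambda B)$. Then
\[
\beta M=\lambda_0uu^\top/B+Z_1+\beta Z_2,
\]
where $Z_1$ cancels the spike on intersecting pairs and $Z_2$ is the noise. By row sums, $\|Z_1\|\le2r^2\lambda_0/p$. Split $Z_2$ according to the positions that $I$ occupies in the sorted set $I\cup I'$. Each of the $\binom tr$ pieces has independent entries that are standard Gaussian or zero, so w.h.p.\ $\|Z_2\|\le3\binom tr\sqrt B$. Hence $\|Z_1+\beta Z_2\|\le1/4$ when $C_t$ is large.

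Take $H_Y(x)=\frac\beta2x^\top Mx$ on $\{\pm1\}^{\mathcal F}$. It is linear in $Y$, and $\lambda\|\Phi(x)\|_2$ is polynomial in $p$. Adding half the identity to $\beta M$ does not change the Gibbs measure, so Theorem~\ref{thm:LMRRW} applies. The chain hits $\{|\ip xu|\ge cB/2\}$ in polynomial time with probability $\Omega(1)$. For fixed $x$, the quantity $\ip xu$ is a degree-$r$ polynomial in $\theta$ with $L^2$ norm $\sqrt B$. By hypercontractivity, this target has guessing probability $\exp(-\Omega(B^{1/r}))$. This is incompatible with \eqref{eq:trap}.
\end{proof}

\section{Proof of the Positive Result for Planted Clique}\label{sec:proofpos}

In this section and the next, $\PC$ is fixed and $w_{ij}=w_{ji}$ are the independent uniform signs that encode the graph before planting, with $w_{ii}=0$. Let $w(S)$ be the sum of $w_{ij}$ over the pairs in $S$, and $w(j,S)=\sum_{i\in S}w_{ij}$. Then $H(S)$ is obtained from $w(S)$ by setting the weights inside $\PC$ to $1$. The argument for part (2) follows the ascending path and drift arguments of \cite{CSZ}.

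\begin{proof}[Proof of Theorem~\ref{thm:pcpos}]
Put $\zeta=\sqrt{K\log n}$. The hypothesis says that $\ell_0\ge\sqrt{C_0}\,\zeta$. Let $S$ have overlap $z<k$, and let $U=S\setminus\PC$. Swapping $u\in U$ for $j\in\PC\setminus S$ changes $H$ by at least
\begin{equation}\label{eq:swap}
z-1+w(j,U)-w(u,S).
\end{equation}
There are at most $n^{2i}$ sets $S$ with $|U|=i$, because $|\PC\setminus S|\le i$. The sum $\sum_{u\in U}|w(u,S)|$ is a maximum of $2^i$ Rademacher sums, each of variance at most $4iK$. By Hoeffding's inequality and a union bound, w.h.p.
\begin{equation}\label{eq:deg}
\sum_{u\in U}|w(u,S)|\le C|U|\zeta\qquad\text{for all }S.
\end{equation}

(1) For $I\subsetneq\PC$, let $U_I\subseteq\PC^c$ maximize $H(I\cup U)$ subject to $|U|=K-|I|$, with ties broken by a fixed rule. Then $U_I$ is independent of the weights at $\PC\setminus I$. There are at most $n^i$ sets $I$ with $|\PC\setminus I|=i$. So w.h.p.\ $\sum_{j\in\PC\setminus I}w(j,U_I)\ge-C|\PC\setminus I|\zeta$ for all $I$. Together with \eqref{eq:swap} and \eqref{eq:deg}, this gives $\Gamma(z+1)\ge\Gamma(z)+z-1-2C\zeta$ for all $z<k$. Part (1) follows for large $C_0$.

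(2) If $K=k$, then $|\PC\setminus S|=|U|$. The union bound for \eqref{eq:deg} also gives $\sum_{j\in\PC\setminus S}|w(j,U)|\le C|U|\zeta$ for all $S$. By \eqref{eq:swap} and Markov's inequality, whenever $z\ge\ell_0/100$, at least half of the $(k-z)^2$ overlap-increasing swaps strictly increase $H$.

While $\ell_0/100\le z\le\ell_0/16$, the overlap therefore rises with probability at least $k/(8n)$. It falls with probability at most $z/k\le k/(16n)$. The initial overlap is at least $\ell_0/2$ w.h.p., and $\ell_0\ge n^{1/3}$. By gambler's ruin, the chance that the overlap then drops below $\ell_0/100$ within $n^5$ steps is at most $n^52^{-\Omega(\ell_0)}=o(1)$. Since $\beta\ge6\log n$, w.h.p.\ no move that decreases $H$ is accepted in this time. As long as $\ell_0/100\le z<k$, each step increases $H$ with probability at least $1/(2kn)\ge n^{-2}$. As $H$ takes at most $k^2$ values, the chain hits $\PC$ within $n^5$ steps w.h.p.
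\end{proof}

\section{Proof of the Negative Result for Planted Clique}\label{sec:proofneg}

\subsection{Proof Strategy}
Put $b=\sqrt{KL}=hL$. Condition \eqref{eq:range} and $k\le K$ imply
\begin{equation}\label{eq:scales}
\ell_0=o(h),\qquad b=o(k),\qquad K=o(n),\qquad h\to\infty.
\end{equation}
Throughout, $n$ is large, $\ell$ is an integer with $\ell_0\le\ell\le h$, and the constants $C,c$ are universal. On $\cA\cup\cB$ we have
\begin{equation}\label{eq:Hw}
w(S)\le H(S)\le w(S)+4\ell^2.
\end{equation}
So it suffices to show that, in the unplanted graph, overlap $\ell$ with the fixed set $\PC$ costs $\Omega(h\ell)$.

The main case is $\beta\ge1/h$, which we assume in the three lemmas below. For a function $f$ on a finite family $\mathcal C$, write $\smax_{\mathcal C}f=\beta^{-1}\log\sum_{S\in\mathcal C}e^{\beta f(S)}$. This is monotone and convex in $f$, and
\[
\max f\le\smax_{\mathcal C}f\le\max f+\beta^{-1}\log|\mathcal C|.
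\]
Without a subscript, $\mathcal C$ consists of all $K$-subsets of $[n]$. Let $F=\smax w$. Let $A(N,M)$ be the expected soft maximum of $w$ over the $M$-subsets of an $N$-set with independent uniform signs. Thus $\E F=A(n,K)$.

Lemma~\ref{lem:incr} bounds the increments of $A$. The next two lemmas simulate a perturbation of the landscape by adding vertices, in the spirit of the cavity method \cite{ASS}. Lemma~\ref{lem:heavy} disposes of the sets in which the vertices of $\PC$ have very large degrees. Lemma~\ref{lem:twin} handles all other sets, by giving each vertex of $\PC$ a twin.

\subsection{Auxiliary Lemmas}
We use two standard inequalities for $x$ uniform on a cube $\{\pm1\}^N$. Let $x^{(i)}$ be $x$ with coordinate $i$ flipped. The logarithmic Sobolev inequality \cite[Theorem 5.1]{BLM} is
\begin{equation}\label{eq:lsi}
\mathrm{Ent}(f^2)\le\sum_i\E\big(f(x)-f(x^{(i)})\big)_+^2.
\end{equation}
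For convex $1$-Lipschitz $f$ and $s\ge0$, convex concentration \cite[Theorem 6.10]{BLM} gives
\begin{equation}\label{eq:tal}
\P(f\ge\E f+s)\le e^{-s^2/8}.
\end{equation}

\begin{lemma}\label{lem:incr}
For $n/2\le N\le2n$ and $K\le M\le2K$,
\[
\text{(a)}\ \ A(N,M+1)-A(N,M)\le Cb,\qquad\qquad\text{(b)}\ \ A(N+1,M)-A(N,M)\le ChK/n.
\]
\end{lemma}

\begin{proof}
(a) Let $Z_M$ be the partition function on $M$-sets. Deleting a uniformly random vertex from an $(M+1)$-set $S$ lowers $w(S)$ by $2w(S)/(M+1)$ on average. By Jensen's inequality,
\[
(N-M)Z_M=\sum_{|S|=M+1}\sum_{u\in S}e^{\beta w(S\setminus u)}\ge(M+1)\,Z_{M+1}\exp\Big(-\frac{2\beta}{M+1}\max_{|S|=M+1}w(S)\Big).
\]
The expected maximum is at most $CKb$, by Hoeffding's inequality and a union bound. Also $\beta^{-1}\log(N/M)\le b$. This proves (a).

(b) Let $V=[N]$ and add a vertex $\star$. For $V'\subseteq V$, let $Z(V')$ be the partition function on $M$-subsets of $V'$. For $u\notin V'$, let $Z_u(V')$ be the partition function on $M$-subsets of $V'\cup\{u\}$ that contain $u$. Let $\pi$ be the Gibbs measure of $w$ on $M$-subsets of $V\cup\{\star\}$, and set
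\[
D=\beta^{-1}\log\frac{Z_\star(V)}{Z(V)},\qquad \varepsilon=\E\,\pi(\star\in S)=\frac M{N+1}.
\]
Then $\varepsilon=\Theta(K/n)$ and $\log(1/\varepsilon)\ge L/2$. Since $\log(1+e^y)\le y_++2e^y/(1+e^y)$,
\[
A(N+1,M)-A(N,M)=\beta^{-1}\E\log(1+e^{\beta D})\le\E D_++2h\varepsilon.
\]
It remains to show that $\E D_+\le Ch\varepsilon$. Let $w_V$ denote the weights inside $V$, and let $\theta=\P(D>0\mid w_V)$. If $D>0$ then $\pi(\star\in S)\ge1/2$. Hence $\E\theta\le2\varepsilon$.

\emph{Step 1: the event $\theta\le\sqrt\varepsilon$.} We use a local tail bound of the kind studied in \cite{DL}. Fix $w_V$. As a function of the weights at $\star$, the variable $D$ is convex, and its partial derivatives lie in $[0,1]$ and sum to $M-1$. So for $f=D_+$ the right side of \eqref{eq:lsi} is at most $4M\theta$. The left side is at least $\log(1/\theta)\,\E[f^2\mid w_V]$, because $f$ is supported on a set of measure $\theta$. By Cauchy--Schwarz,
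\[
\E[D_+\mid w_V]\le\sqrt{\theta\,\E[f^2\mid w_V]}\le2\theta\sqrt{M/\log(1/\theta)}.
\]
Therefore $\E[D_+\mathbf 1\{\theta\le\sqrt\varepsilon\}]\le Ch\varepsilon$.

\emph{Step 2: the event $\theta>\sqrt\varepsilon$ is rare.} Let $V_1$ be an independent uniformly random subset of $V$ of size $r=\lfloor N/(16M)\rfloor$, and let $V_0=V\setminus V_1$. A fixed set of at most $M$ vertices meets $V_1$ with probability at most $1/16$. Call $u\notin V_0$ \emph{useful} if $Z_u(V_0)\ge Z(V_0)/2$. Let $\theta'$ be the probability that $\star$ is useful, given $V_0$ and $w_{V_0}$.

Fix $w_V$ with $\theta>0$. For any weights at $\star$ with $D>0$, Markov's inequality shows that, except with probability $1/8$ over $V_1$,
\[
Z_\star(V_0)\ge Z_\star(V)/2\ge Z(V_0)/2 .
\]
A second use of Markov's inequality gives $\theta'\ge\theta/2$, except with probability $1/4$ over $V_1$. Next, if some vertex of $V_1$ is useful, then the sets meeting $V_1$ carry at least a third of $Z(V)$. This has probability at most $3/16$. So with probability at least $1/2$ over $V_1$, we have $\theta'\ge\theta/2$ and no vertex of $V_1$ is useful.

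On the other hand, given only $V_0$ and $w_{V_0}$, the vertices of $V_1$ are useful independently, each with probability $\theta'$. Hence
\[
\tfrac12\,\P(\theta>\sqrt\varepsilon)\le(1-\sqrt\varepsilon/2)^r\le e^{-c/\sqrt\varepsilon}.
\]

\emph{Step 3: a second moment bound.} Let $[\,\cdot\,]$ denote the average in which $U\cup\{\star\}$ is drawn from $\pi(\cdot\mid\star\in S)$ and $u$ is uniform in $V\setminus U$. Then
\[
MZ(V)=(N-M+1)\,Z_\star(V)\,\big[e^{\beta(w(u,U)-w(\star,U))}\big].
\]
Since $N-M+1\ge M$, Jensen's inequality gives $D\le[w(\star,U)-w(u,U)]$. Let $\|w\|$ be the operator norm of the weight matrix, so that $\E\|w\|^2\le Cn$. Every set $S$ with $|S|\le M$ satisfies $\sum_jw(j,S)^2\le M\|w\|^2$. This gives $[w(u,U)^2]\le C\varepsilon\|w\|^2$.

On the event $D>0$ we also have $[w(\star,U)^2]\le2\sum_S\pi(S)w(\star,S)^2$. The expectation of the last sum does not change if $\star$ is replaced by any other vertex. Averaging over the $N+1$ vertices bounds it by $\varepsilon\,\E\|w\|^2$. Altogether, $\E D_+^2\le CK$.

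By Cauchy--Schwarz and Step 2, $\E[D_+\mathbf 1\{\theta>\sqrt\varepsilon\}]\le C\sqrt K\,e^{-c/\sqrt\varepsilon}\le Ch\varepsilon$. With Step 1, this proves (b).
\end{proof}

\subsection{Sets with large degrees}
Define $\load(S)=\sum_{j\in S\cap\PC}|w(j,S\setminus\PC)|$.

\begin{lemma}\label{lem:heavy}
Let $\Xi=\smax_{\cB}(w+\load)$. Then $\E(\Xi-F)_+\le C\ell b$.
\end{lemma}

\begin{proof}
Let $\E'$ denote expectation given the weights inside $\PC^c$. For a vertex $j\notin\PC^c$, let $w_j\in\{\pm1\}^{\PC^c}$ be its row of weights into $\PC^c$. For $y\in\R^{\PC^c}$, let $\Psi_z(y)$ be the soft maximum of $w(U)+\sum_{u\in U}y_u$ over the $(K-z)$-subsets $U$ of $\PC^c$. The function $\Psi_z$ is convex and $\sqrt K$-Lipschitz.

For $S\in\cB$ with $I=S\cap\PC$ and $U=S\setminus\PC$,
\[
w(S)+\load(S)=w(I)+w(U)+2\max_{I'\subseteq I}\sum_{j\in I'}w(j,U).
\]
The number of pairs $I'\subseteq I\subseteq\PC$ with $|I|\le2\ell$ is at most $(ek/\ell)^{2\ell}$. Since $\ell\ge\ell_0$, this is at most $e^{2\ell L}$. Also $w(I)\le2\ell^2\le2\ell b$. Therefore
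\[
\Xi\le4\ell b+\max_{I,I'}G_{I,I'},\qquad G_{I,I'}=\Psi_{|I|}\Big(2\sum_{j\in I'}w_j\Big).
\]
Each $G_{I,I'}$ is a convex, $2\sqrt{2\ell K}$-Lipschitz function of the rows $w_j$. By \eqref{eq:tal} and a union bound,
\begin{equation}\label{eq:dev}
\E\max_{I,I'}\big(G_{I,I'}-\E'G_{I,I'}\big)_+\le C\sqrt{\ell K\cdot\ell L}=C\ell b.
\end{equation}

To bound the conditional means, add $14\ell$ new vertices to $\PC^c$, with independent weights and rows $y_1,\dots,y_{14\ell}$. Let $F^+$ be the soft maximum of $w$ over the $(K+12\ell)$-subsets of the enlarged set, and let $\bar F=\E'F^+$. For $0\le z\le2\ell$, keep only the sets whose new vertices are exactly the first $12\ell+z$. The weights among the new vertices then contribute an additive term of mean zero, so
\begin{equation}\label{eq:forced}
\E'\,\Psi_z(y_1+\dots+y_{12\ell+z})\le\bar F.
\end{equation}

The sum of seven independent signs, conditioned on its sign $\sigma$, has mean $\frac{35}{16}\sigma$. For a symmetric random vector $X$, the function $s\mapsto\E'\Psi_z(sX)$ is even and convex, hence nondecreasing for $s\ge0$. Take $z=|I|$, and note that $7|I'|\le12\ell+z$. Group the first $7|I'|$ new rows into blocks of seven, and condition on the coordinatewise signs of the block sums. These sign vectors are distributed as $(w_j)_{j\in I'}$, and Jensen's inequality gives
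\[
\E'G_{I,I'}\le\E'\,\Psi_z\Big(\tfrac{35}{16}\sum_{j\in I'}w_j\Big)\le\E'\,\Psi_z(y_1+\dots+y_{12\ell+z})\le\bar F.
\]
With \eqref{eq:dev}, this shows that $\E(\Xi-\bar F)_+\le C\ell b$.

Finally, let $F_0=\Psi_0(0)$. Then $F_0\le F$. Also $F_0\le\bar F$, by \eqref{eq:forced} with $z=0$ and Jensen's inequality. By Lemma~\ref{lem:incr},
\[
\E(\bar F-F)_+\le\E(\bar F-F_0)=A(n-k+14\ell,\,K+12\ell)-A(n-k,\,K)\le C\ell b.\qedhere
\]
\end{proof}

\subsection{Twins}

\begin{lemma}\label{lem:twin}
Fix $R\ge1$. Let $\cB_R=\{S\in\cB:\load(S)\le R\ell b\}$ and $\tau=\ell h/(288R)$. For $n$ large in terms of $R$,
\[
\E\big[\smax(w+\tau\mathbf 1_{\cB_R})-F\big]\le C\ell_0h.
\]
\end{lemma}

\begin{proof}
Put $\eta=1/(576R^2L)$. For large $n$ we have $\eta K\ge1$, since $h\to\infty$. Give each $j\in\PC$ a twin $j'$. For $u\in\PC^c$, set $w_{j'u}=w_{ju}\xi_{ju}$, where the $\xi_{ju}$ are independent signs equal to $-1$ with probability $\eta$. For distinct $i,j\in\PC$, give all four pairs between $\{i,i'\}$ and $\{j,j'\}$ the weight $w_{ij}$. Let $F'$ be the soft maximum of $w$ over those $K$-subsets of the $n+k$ vertices that contain no pair $\{j,j'\}$. We show that
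\begin{equation}\label{eq:sandwich}
\E\smax(w+\tau\mathbf 1_{\cB_R})\le\E F'\le A(n+k,K).
\end{equation}
The lemma follows, because $A(n+k,K)\le A(n,K)+C\ell_0h$ by Lemma~\ref{lem:incr}(b).

\emph{Lower bound.} Take a $K$-set $S\subseteq[n]$, let $U=S\setminus\PC$, and let $D_j=w(j',U)-w(j,U)$. Replace each $j\in S\cap\PC$ with $D_j>0$ by its twin. This map is injective, and it raises the weight by $\sum_{j\in S\cap\PC}(D_j)_+$. By convexity of the soft maximum,
\[
\E_\xi F'\ge\smax\Big(S\mapsto w(S)+\sum_{j\in S\cap\PC}\E_\xi(D_j)_+\Big).
\]
The added term is always nonnegative. Now let $S\in\cB_R$, so that $|U|\ge K/2$. We have $\E_\xi D_j=-2\eta\,w(j,U)$. The centered variable $X=D_j-\E_\xi D_j$ is a sum of independent terms bounded by $2$, with variance $\sigma^2=4\eta(1-\eta)|U|\ge\eta K\ge1$. So $\E X^4\le3\sigma^4+4\sigma^2\le7\sigma^4$. H\"older's inequality gives $\E|X|\ge\sigma/\sqrt7$, and thus $\E X_+\ge\sigma/6$. Therefore
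\[
\sum_{j\in S\cap\PC}\E_\xi(D_j)_+\ge\frac{\ell\sqrt{\eta K}}6-2\eta\load(S)\ge\frac{\ell h}{144R}-\frac{\ell h}{288R}=\tau.
\]

\emph{Upper bound.} We separate the twins one pair at a time. At each stage the vertices are divided into classes: each pair $\{j,j'\}$ that is not yet separated is a class, and every other vertex is a class by itself. The weights joining different pairs of classes are independent. An unseparated pair is joined to a vertex of $\PC^c$ by the correlated signs above. Any other two classes are joined by one common uniform sign. The first stage is the model of $F'$. In the last stage all weights are independent, so the expected soft maximum is at most $A(n+k,K)$. It suffices to show that separating one pair $\{j,j'\}$ does not decrease the expected soft maximum.

Condition on all weights not incident to $j$ or $j'$, and let $y,y'$ be the rows of these two vertices. No allowed set contains both. So the partition function has the form $Z_0+Z_1(y)+Z_1(y')$, with $Z_0>0$ and the same function $Z_1\ge0$ in both places.

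The law of a single row is the same before and after the separation. Afterwards, $y$ and $y'$ are independent. Beforehand, they are conditionally independent and identically distributed. Indeed, $(w_{ju},w_{j'u})$ has the law of $(\chi_u\xi_u^1,\chi_u\xi^2_u)$, where $\chi_u$ is a uniform sign and $\xi_u^1,\xi_u^2$ are independent signs of mean $\sqrt{1-2\eta}$. We condition on the $\chi_u$ and on the entries that the two rows share. By Jensen's inequality, before the separation we have, for all $s>0$,
\[
\E\big[e^{-sZ_1(y)}e^{-sZ_1(y')}\big]\ge\big(\E\,e^{-sZ_1(y)}\big)^2,
\]
and after it we have equality. Since $\log z=\int_0^\infty(e^{-s}-e^{-sz})\,\frac{ds}s$, the separation does not decrease $\E\log(Z_0+Z_1(y)+Z_1(y'))$. This proves \eqref{eq:sandwich}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pcneg}}
Let $C$ be the constant of Lemma~\ref{lem:heavy}. Take $R=2+2C/\delta$ and $c_\delta=1/(3456R)$. By \eqref{eq:scales}, $\ell=\lfloor c_\delta h\rfloor\to\infty$ and $\ell_0=o(\ell)$. All estimates below are uniform in $\beta$.

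Let $\pi^0\propto e^{\beta w}$ be the Gibbs measure before planting. By symmetry, $\E\pi^0$ is uniform on $K$-sets. Hence
\[
\E\,\pi^0(\cA^c)\le\binom k\ell(K/n)^\ell\le(e\ell_0/\ell)^\ell\le e^{-10\ell}.
\]
By Markov's inequality, w.h.p.
\begin{equation}\label{eq:null}
\pi^0(\cA^c)\le e^{-9\ell}\le1/2.
\end{equation}

\emph{Part (1) for $\beta\le1/h$.} By \eqref{eq:Hw}, \eqref{eq:null} and $\ell\le h$,
\[
\pi_\beta(\cB)/\pi_\beta(\cA)\le2e^{-9\ell+4\beta\ell^2}\le2e^{-5\ell}\le e^{-\ell^2/h}.
\]

\emph{Part (1) for $\beta\ge1/h$.} By Lemma~\ref{lem:heavy} and Markov's inequality, $\Xi\le F+(R-1)\ell b$ with probability at least $1-\delta/2$. In that case
\[
\smax_{\cB\setminus\cB_R}w\le\Xi-R\ell b\le F-\ell b\le F-\tau/2.
\]
The random variable in Lemma~\ref{lem:twin} is nonnegative, and its mean is at most $C\ell_0h=o(\tau)$. So w.h.p.\ it is at most $\tau/2$, which gives $\smax_{\cB_R}w\le F-\tau/2$. Since $\beta^{-1}\log2\le h$, the two bounds give $\smax_{\cB}w\le F-\tau/2+h$. By \eqref{eq:null}, $\smax_{\cA}w\ge F-h$.

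Our choice of $c_\delta$ gives $\tau/2\ge6\ell^2$, and $2h\le\ell^2$ for large $n$. So by \eqref{eq:Hw}, with probability at least $1-\delta/2-o(1)$,
\begin{equation}\label{eq:final}
\smax_{\cB}H-\smax_{\cA}H\le-\tau/2+2h+4\ell^2\le-\ell^2.
\end{equation}
This is part (1).

\emph{Part (2).} Apply \eqref{eq:final} with $\beta=n$. Then soft maxima exceed maxima by less than $1$. Since $H$ is integer-valued, $\max_{\cB}H\le\max_{\cA}H-\ell^2$. This is the first inequality.

For the second, let $U^*$ maximize $w$ over the $K$-subsets of $\PC^c$. Letting $\beta\to\infty$ in Lemma~\ref{lem:incr}(b) gives $\E[\max_Sw(S)-w(U^*)]\le C\ell_0h=o(k^2)$. Also $\ell^2=o(k^2)$. By \eqref{eq:Hw} and Markov's inequality, w.h.p.
\[
\max_{\cA}H\le w(U^*)+o(k^2).
\]
By averaging, some $(K-k)$-subset $U'$ of $U^*$ has $w(U')\ge w(U^*)-\frac{2k}K|w(U^*)|$. W.h.p.\ $|w(U^*)|\le CKb$, so this loss is $O(kb)=o(k^2)$. We can choose $U'$ using only the weights inside $\PC^c$. Then $\sum_{j\in\PC}w(j,U')$ has mean zero and variance at most $kK=o(k^4)$. Hence w.h.p.
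\[
\Gamma(k)\ge H(\PC\cup U')\ge w(U^*)+\binom k2-o(k^2)>\max_{\cA}H.
\]
This completes the proof.\qed

\end{document}
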